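\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\dH}{\dim_{\mathrm H}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{Definition}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sums of horseshoe Cantor sets with arbitrary sets]{Sums of horseshoe Cantor sets with arbitrary sets and the Fibonacci Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be the set in which a curve crosses the stable lamination of a smooth surface horseshoe. We show that if this lamination is not smooth, then for every Borel set $K$ the sum $C+K$ has Hausdorff dimension $\min\{1,\dH C+\dH K\}$, and has positive Lebesgue measure when $\dH C+\dH K>1$. No parameter is excluded, and no structure is required of $K$. The analogous statements hold for convolutions of equilibrium states with arbitrary measures. As an application, we obtain the same conclusions for the spectrum and the density of states of the Fibonacci Hamiltonian, at every coupling.
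\end{abstract}

\maketitle

\section{Introduction}

\subsection{Sums of dynamically defined Cantor sets}

Arithmetic sums of Cantor sets govern homoclinic bifurcations and the spectra of separable operators. In both settings the sets come from horseshoes.

Let $f$ be a $C^\infty$ diffeomorphism of a surface. A \emph{horseshoe} is an infinite, totally disconnected, transitive, locally maximal hyperbolic set $\Lambda$, with splitting $E^s\oplus E^u$. Let $\gamma$ be a smooth embedded curve, parameterized by $\R$, that meets $W^s(\Lambda)$ and is transversal to its leaves. We study
$$
C=\gamma^{-1}(W^s(\Lambda)).
$$
Locally this is a dynamically defined Cantor set, in general only of class $C^{1+\alpha}$. One always has $\dH(C+K)\le\dH C+\dH K$. The basic questions are whether $\dH(C+K)$ is as large as this bound allows, and whether $\mathrm{Leb}(C+K)>0$ when the right-hand side exceeds one.

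The known answers are of two kinds. Those of the first kind discard exceptional systems. Moreira and Yoccoz \cite{MY} found intervals in the sum of a generic pair of dynamically defined Cantor sets. Damanik and Gorodetski \cite{DG}, building on \cite{DGS}, allowed an arbitrary compact $K$. They proved that $\mathrm{Leb}(C_\lambda+K)>0$ for almost every member of a family of horseshoes along which the dimension has nonzero derivative. The exceptional parameters depend on $K$ and are not identified.

Results of the second kind treat a given set, but require structure of both summands. This is so for the dimension formulas of Hochman and Shmerkin \cite{HS}. Py\"or\"al\"a \cite{Py} computed the dimension of the convolution of a nonlinear self-conformal measure with an Ahlfors regular or self-conformal measure, and left arbitrary measures aside. Algom, Rodriguez Hertz and Wang \cite{ARW} recently proved absolute continuity for such pairs, for systems of class $C^2$.

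We treat a given horseshoe and an arbitrary $K$. The irregularity of the stable lamination, which keeps $C$ outside the $C^2$ theory, becomes our hypothesis.

\begin{Definition}
A horseshoe $\Lambda$ is \emph{rough} if there are $z\in\Lambda$ and $j\ge1$ such that no $C^j$ line field along a neighborhood of $z$ in $W^u(z)$ agrees with $E^s$ at the points of $\Lambda$.
\end{Definition}

Roughness can be achieved by an arbitrarily small perturbation, and it can be checked by a finite computation at one periodic point; see Lemma~\ref{l.rough}. Our first main result is the following.

\begin{theorem}\label{t.sets}
Let $\Lambda$ be a rough horseshoe. Then for every nonempty Borel set $K\subset\R$,
$$
\dH(C+K)=\min\{1,\dH C+\dH K\}.
$$
If $\dH C+\dH K>1$, then $\mathrm{Leb}(C+K)>0$.
\end{theorem}

This follows from a statement about measures. Let $\mu$ be the equilibrium state of a H\"older potential on $\Lambda$. Restrict $\mu$ to a nonempty open and closed subset of $\Lambda$, move it to the curve by a stable holonomy, and pull it back by $\gamma$. We call the result a \emph{transverse measure} of $\mu$. Its dimension is $h/\chi$, where $h$ is the entropy and $\chi$ the positive Lyapunov exponent of $\mu$ \cite{Man}. For any measure $\eta$ we write $\dH\eta=\inf\{\dH E:\eta(E)>0\}$.

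\begin{theorem}\label{t.measures}
Let $\nu$ be a transverse measure of an equilibrium state on a rough horseshoe.
\begin{itemize}
\item[(a)] For every $0<\beta<\dH\nu$ there are $p>1$ and $A>0$ such that
\begin{equation}\label{e.smoothing}
\|\nu*g\|_p\le A\,\xi^{-\beta(1-1/p)}\|g\|_p
\end{equation}
whenever $\xi\ge1$ and $g\in L^p(\R)$ has Fourier transform supported in $[\xi,2\xi]$.
\item[(b)] For every nonzero finite Borel measure $\eta$ on $\R$,
$$
\dH(\nu*\eta)\ge\min\{1,\dH\nu+\dH\eta\}.
$$
If $\dH\nu+\dH\eta>1$, then $\nu*\eta$ is absolutely continuous.
\end{itemize}
\end{theorem}

Estimate \eqref{e.smoothing} is what interpolation between $L^1$ and $L^2$ would give if $\nu$ had the optimal Fourier decay $|\widehat\nu(\xi)|\lesssim|\xi|^{-\beta/2}$. We do not prove such decay, only this consequence of it for $p$ near $1$. Still, \eqref{e.smoothing} implies that $\widehat\nu$ decays at some polynomial rate. Leclerc \cite{Le} proved polynomial decay in the area-preserving case, when the invariant distributions are not $C^2$.

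The table compares the results for dimension sum greater than one.

\begin{center}\small
\begin{tabular}{|l|l|l|l|}
\hline
& First summand & Second summand & Conclusion\\ \hline
\cite{MY} & generic & dynamical, generic & interval\\ \hline
\cite{DG} & a.e.\ horseshoe in a family & any fixed compact set & positive measure\\ \hline
\cite{ARW} & nonlinear, $C^2$ & self-conformal or regular & positive measure\\ \hline
Here & every rough horseshoe & every Borel set & positive measure\\ \hline
\end{tabular}
\end{center}

\begin{remark}
(a) Some hypothesis on $\Lambda$ is needed. The middle-third set $C_{1/3}$ comes from a horseshoe with parallel stable leaves. Let $K$ consist of the points of $[0,1]$ whose ternary digits in places $n^2$ and $n^2+1$ vanish for all $n$. Then $\dH K=1$. However, the set $3^{n^2-1}(C_{1/3}+K)$ misses $(4/9,5/9)$ modulo $1$ for every $n$, so $C_{1/3}+K$ is null. We do not classify the horseshoes with smooth lamination.

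(b) Positive measure cannot be improved to nonempty interior. The null set $\mathbb Q-C$ is disjoint from some compact set $K$ of positive measure, and then $C+K$ contains no rational number.
\end{remark}

The proof rests on a decoupling inequality in $L^p$ for $p$ close to $1$ (Lemma~\ref{l.dec}). Two long pieces of $C$ either nearly coincide after a translation, or slide relative to each other when later symbols of the itinerary are changed. Sliding produces cancellation. Roughness ensures that near coincidences are rare.

Several ingredients have precedents. Lemma~\ref{l.dec} is related to the Marstrand theorem for uniformly perfect measures of directions in \cite{OS,CSWZ}, although we do not use that work. The iteration, with a norm combining a supremum and a Lipschitz constant, follows Dolgopyat's method in the form given by Dyatlov and Jin \cite{DJ}. The idea of measuring the irregularity of an invariant bundle modulo polynomials comes from Tsujii and Zhang \cite{TZ}, and was used for horseshoes in \cite{Le}. Theorems~\ref{t.sets} and~\ref{t.measures} are proved in Section~\ref{s.sums}.

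\subsection{An application to the Square Fibonacci Hamiltonian}

For $\lambda>0$ and $\alpha=(\sqrt5-1)/2$, the Fibonacci Hamiltonian acts on $\ell^2(\Z)$ by
$$
[H_{\lambda,\omega}\psi](n)=\psi(n+1)+\psi(n-1)+\lambda\chi_{[1-\alpha,1)}(n\alpha+\omega\bmod 1)\psi(n).
$$
Let $\Sigma_\lambda$ be its spectrum, which is independent of $\omega$, and let $\nu_\lambda$ be its density of states measure. For a bounded self-adjoint operator $B$, the separable operator $H_{\lambda,\omega}\otimes1+1\otimes B$ has spectrum $\Sigma_\lambda+\sigma(B)$. If $B$ is an ergodic Schr\"odinger operator with density of states $\eta$, the separable operator has density of states $\nu_\lambda*\eta$.

\begin{theorem}\label{t.fib}
For every $\lambda>0$, the conclusions of Theorem~\ref{t.sets} hold for $C=\Sigma_\lambda$, and those of Theorem~\ref{t.measures} hold for $\nu=\nu_\lambda$. In particular, for every bounded self-adjoint $B$ with $\dH\Sigma_\lambda+\dH\sigma(B)>1$, the spectrum of $H_{\lambda,\omega}\otimes1+1\otimes B$ has positive Lebesgue measure.
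\end{theorem}

Thus the second factor may be almost periodic, random or neither. Taking it to be another Fibonacci Hamiltonian gives the square model, with spectrum $\Sigma_{\lambda_1}+\Sigma_{\lambda_2}$ and density of states $\nu_{\lambda_1}*\nu_{\lambda_2}$.

\begin{coro}\label{c.square}
Let $\lambda_1,\lambda_2>0$, possibly equal. Put $D_\Sigma=\dH\Sigma_{\lambda_1}+\dH\Sigma_{\lambda_2}$ and $D_\nu=\dH\nu_{\lambda_1}+\dH\nu_{\lambda_2}$. The Square Fibonacci Hamiltonian has the following properties.
\begin{itemize}
\item[(a)] If $D_\nu>1$, its density of states is absolutely continuous.
\item[(b)] If $D_\nu<1<D_\Sigma$, its spectrum has positive measure and its density of states is singular.
\item[(c)] If $D_\Sigma\le1$, its spectrum has Hausdorff dimension $D_\Sigma$.
\end{itemize}
\end{coro}

The singularity in (b) is proved in \cite{DG}. Part (a) and the positive measure in (b) were obtained for almost every pair of couplings in \cite{DGS,DGY,DG}. The question of removing the exceptional set was raised in \cite{DGS}.

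\section{Sums of Dynamically Defined Cantor Sets}\label{s.sums}

\subsection{A decoupling inequality}

Fix a finite, strongly connected directed graph that is not a single cycle. Its edges are \emph{letters} and its finite paths are \emph{words}. Let $\Omega$ be the space of infinite paths, $\Omega_i$ the paths starting at the vertex $i$, and $\Omega_w$ the paths that can follow the word $w$. We write $[w]$ for a cylinder and $\omega|n$ for the first $n$ letters of $\omega$. Concatenations are always understood to be admissible.

Let $\PP$ be the invariant Gibbs measure of a H\"older potential on $\Omega$, and set $\PP_w(E)=\PP(wE)/\PP[w]$ for $E\subset\Omega_w$. Fix $\rho<1$ close to $1$. For a function $G$ with values in a normed space, put
$$
\Lip G=\sup_w\rho^{-|w|}\operatorname{diam}G([w]),
$$
where the empty word is included. By the Gibbs property \cite{Bo}, $\PP[wa]\gtrsim\PP[w]$ for letters $a$, and $\PP_w\asymp\PP$ on $\Omega_w$. Moreover, if $u$ and $v$ end in the same $n\ge1$ letters, then
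\begin{equation}\label{e.gibbs}
\sup\Big|\frac{d\PP_u}{d\PP_v}-1\Big|+\Lip\frac{d\PP_u}{d\PP_v}\lesssim\rho^n.
\end{equation}

Fix constants $0<c_0<1<C_0$. For a finite family $(h_\theta)_{\theta\in\Theta}$ of real functions on $\Omega_i$, define pseudometrics on $\Theta$ by
$$
d_w(\theta,\theta')=\osc_{[w]}(h_\theta-h_{\theta'}),
$$
where $\osc=\sup-\inf$. We call the family \emph{regular} if for all words $w,v$,
\begin{equation}\label{e.regular}
c_0^{|v|}d_w\le d_{wv}\le C_0\rho^{|v|}d_w.
\end{equation}
Choose $n_0$ with $C_0\rho^{n_0}\le1/12$, and let $k$ be the number of words of length $n_0$. Regularity has two consequences.
\begin{itemize}
\item[(R1)] If $r\ge s$, a set of $d_w$-diameter at most $r$ contains at most $(4r/s)^k$ points that are $s$-separated.
\item[(R2)] Let $H=h_\theta-h_{\theta'}$ and $\omega\in[w]$. The points $\omega'\in[w]$ with $|H(\omega')-H(\omega)|\ge d_w(\theta,\theta')/4$ have conditional probability $\gtrsim1$.
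\end{itemize}
For (R1), evaluate the functions at one point of each cylinder $[wv]$ with $|v|=n_0$. This embeds $(\Theta,d_w)$ in a normed space of dimension at most $k$ with distortion at most $6/5$. For (R2), the inequality holds on a whole cylinder $[wv]$ with $|v|=n_0$.

Let $\mathcal B_p$ be the space of functions in $L^p(\R)$ with Fourier transform supported in $[1,2]$, and let $\tau_sg=g(\cdot-s)$. Bernstein's inequality gives $\|\tau_sg-g\|_p\lesssim|s|\,\|g\|_p$ on $\mathcal B_p$. We write $\EE$ for the average over $\omega\in\Omega_i$ with respect to $\PP$, and put $C_1=k\log(16/c_0)$.

\begin{lemma}\label{l.dec}
Given $T\ge1$ and $0<\zeta\le1/4$, there are arbitrarily large $L$ for which the following holds, with $\varepsilon=T/L$ and $p=1+\varepsilon$. Let $(h_\theta)_{\theta\in\Theta}$ be regular and $\zeta$-separated for $d_\emptyset$. For each word $w$ of length $L$ there is a partition $\mathcal P_w$ of $\Theta$, with a center chosen in each class, such that:
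\begin{itemize}
\item[(i)] each class has $d_w$-diameter at most $4\zeta$ and at most $e^{C_1L}$ elements, and the centers are $\zeta$-separated for $d_w$;
\item[(ii)] for all $g_\theta\in\mathcal B_p$,
$$
\EE\sum_{S\in\mathcal P_{\omega|L}}\Big\|\sum_{\theta\in S}\tau_{h_\theta(\omega)}g_\theta\Big\|_p^p\le3\sum_{\theta\in\Theta}\|g_\theta\|_p^p.
$$
\end{itemize}
\end{lemma}

H\"older's inequality gives (ii) with $e^{C_1T}$ in place of $3$. The point is that the constant does not depend on $T$.

\begin{proof}
Put $C_2=2(384/c_0)^k$. Choose $\ell$ with $C_0\rho^\ell\le1/2$ and $C_2^{T/\ell}\le2$, and set $\sigma=\zeta c_0^\ell$. We take $L=J\ell$ with $J$ large, so that $p\le2$. In this proof implicit constants may depend on $T,\zeta,\ell$, but not on $J$ or on the functions.

\smallskip
\emph{Step 1: The partitions.} Let $\mathcal P_\emptyset$ consist of singletons. Given $\mathcal P_w$ and a word $v$ of length $\ell$, select among the centers of $\mathcal P_w$ a maximal $\zeta$-separated set for $d_{wv}$. Attach every other class to a selected center within distance $\zeta$ of its own center. This defines a coarser partition $\mathcal P_{wv}$. Since $d_{wv}\le d_w/2$, induction shows that each class lies within $2\zeta$ of its center. Now (i) follows from \eqref{e.regular} and (R1).

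Call the classes of $\mathcal P_w$ contained in a class of $\mathcal P_{wv}$ its \emph{children}. By (R1), a class has at most $(16c_0^{-\ell})^k$ children. A $d_{wv}$-ball of radius $\sigma$ lies in a $d_w$-ball of radius $\zeta$, so it meets at most $24^k$ children.

\smallskip
\emph{Step 2: A martingale.} We may assume that all $g_\theta$ are nonzero and that $\sum\|g_\theta\|_p^p=1$. Let $R\ge1$ be a constant, to be fixed in Step 3 in terms of $\sigma$ alone. Let $w_\theta$ be the convolution of $|g_\theta|$ with the probability density $(2R)^{-1}(1+|y|/R)^{-2}$. Since $g_\theta$ is reproduced by convolution with a fixed Schwartz function,
\begin{equation}\label{e.weights}
|g_\theta|+|g_\theta'|\lesssim Rw_\theta,\qquad w_\theta(y+s)\le(1+|s|/R)^2w_\theta(y),\qquad\|w_\theta\|_p\le\|g_\theta\|_p.
\end{equation}
For $S\subset\Theta$ put
$$
g_S(\omega,y)=\sum_{\theta\in S}g_\theta(y-h_\theta(\omega)),\qquad W_S(\omega,y)=\sum_{\theta\in S}w_\theta(y-h_\theta(\omega)).
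$$
On the space of triples $(\theta,\omega,y)$, let $S_j$ be the class of $\theta$ in $\mathcal P_{\omega|j\ell}$, for $0\le j\le J$. Put $W_j=W_{S_j}$ and $M_j=g_{S_j}/W_j$, so that $|M_j|\lesssim1$. Let $\mm$ have density $W_J^\varepsilon W_0$ with respect to the product of counting measure, the normalized measure $\PP$ and Lebesgue measure. Its total mass is $\EE\sum_{S\in\mathcal P_{\omega|L}}\int W_S^p\,dy\le e^{C_1T}$.

Let $\mathcal F_j$ be generated by $(\omega,y,S_j)$. These $\sigma$-algebras increase as $j$ decreases. Given $\mathcal F_j$, the index $\theta$ has the distribution $q_j(\theta)=W_{\{\theta\}}/W_j$ on $S_j$. Hence $M_j$ is the conditional expectation of $M_0$ given $\mathcal F_j$. The left-hand side of (ii) equals $\int|M_J|^p\,d\mm$.

Let $U_j$ be the probability that two independent samples from $q_j$ are at $d_{\omega|j\ell}$-distance at least $\sigma$. We claim that
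\begin{equation}\label{e.key}
\sum_{j=1}^J\int|M_j|^2\,U_j\,(W_j/W_J)^\varepsilon\,d\mm\lesssim\sqrt J.
\end{equation}

\smallskip
\emph{Step 3: Proof of \eqref{e.key}.} Fix $j$, a word $w$ of length $j\ell$, a class $S\in\mathcal P_w$, and $\omega,\omega'\in[w]$. Put $j'=\max\{0,j-\lceil\sqrt J\rceil\}$ and $t_\theta=h_\theta(\omega')-h_\theta(\omega)$. The class $S_{j'}$ of $\theta\in S$ is the same for $\omega$ and $\omega'$, and its $d_w$-diameter is $\lesssim\rho^{\sqrt J}$. So \eqref{e.weights} gives
$$
|M_{j'}(\theta,\omega',y+t_\theta)-M_{j'}(\theta,\omega,y)|\lesssim\rho^{\sqrt J}.
$$
Let $a=(g_S/W_S)(\omega,\cdot)$ and $a_*=(g_S/W_S)(\omega',\cdot)$. It follows that $|a(y)-a_*(y+t_\theta)|\lesssim e_\theta(y)$, where
$$
e_\theta(y)=|M_j-M_{j'}|(\theta,\omega,y)+|M_j-M_{j'}|(\theta,\omega',y+t_\theta)+\rho^{\sqrt J}.
$$
Apply this to two indices $\theta,\theta'\in S$, and put $s=t_\theta-t_{\theta'}\in[-1,1]$. We obtain
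\begin{equation}\label{e.shift}
|a(y+s)-a(y)|\lesssim e_\theta(y)+e_{\theta'}(y+s).
\end{equation}

Consider the weight $V=W_S^{p-2}W_{\{\theta\}}W_{\{\theta'\}}$, evaluated at $(\omega,y)$. We show that
\begin{equation}\label{e.poincare}
\|a\|_{L^2(V)}\lesssim\|a(\cdot+s)-a\|_{L^2(V)}\qquad\text{if }\sigma/4\le|s|\le1.
\end{equation}
The function $\xi\mapsto e^{is\xi}-1$ is bounded away from zero on $[1/2,3]$. Hence $g_S$ is the convolution of $g_S(\cdot+s)-g_S$ with a kernel whose Schwartz seminorms are bounded in terms of $\sigma$. A shift by $z$ changes $V/W_S^2$ by a factor of at most $(1+|z|)^{10}$. So this convolution has norm at most $C_\sigma$ on $L^2(V/W_S^2)$, independently of $R$. By \eqref{e.weights},
$$
|g_S(y+s)-g_S(y)|\le W_S(y)\big(4|a(y+s)-a(y)|+3|a(y)|/R\big).
$$
Therefore $\|a\|_{L^2(V)}\le4C_\sigma\|a(\cdot+s)-a\|_{L^2(V)}+3C_\sigma R^{-1}\|a\|_{L^2(V)}$. All these norms are finite. Taking $R=1+6C_\sigma$ gives \eqref{e.poincare}.

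If $d_w(\theta,\theta')\ge\sigma$, then by (R2) we have $|s|\ge\sigma/4$ for a set of $\omega'\in[w]$ of conditional probability $\gtrsim1$. Combine \eqref{e.shift} and \eqref{e.poincare}, and use $V(y-s)\lesssim V(y)$. Summing over $\theta,\theta'$ yields
$$
\int|a|^2U_jW_S^p\,dy\lesssim\EE_{\omega'\in[w]}\sum_{\theta\in S}\int e_\theta^2\,W_S^\varepsilon W_{\{\theta\}}\,dy.
$$
Now average over $\omega\in[w]$. Passing from $(\omega,y)$ to $(\omega',y+t_\theta)$ preserves $W_{\{\theta\}}$ and changes $W_S$ by a factor of at most $4$. So the first two terms of $e_\theta$ make comparable contributions. Summing over $S$ and $w$, and using $W_j\le W_J$ on the right, we get
$$
\int|M_j|^2U_j(W_j/W_J)^\varepsilon\,d\mm\lesssim\int|M_j-M_{j'}|^2\,d\mm+\rho^{2\sqrt J}.
$$
Martingale increments are orthogonal, and each occurs in at most $\lceil\sqrt J\rceil$ of the differences $M_j-M_{j'}$. Since $\int|M_0|^2d\mm\lesssim1$, summation over $j$ proves \eqref{e.key}.

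\smallskip
\emph{Step 4: Conclusion.} For each $j\ge1$ choose an $\mathcal F_j$-measurable $\theta_j^*\in S_j$ such that the event $d_{\omega|j\ell}(\theta,\theta_j^*)\ge\sigma$ has $q_j$-probability at most $U_j$. When this event occurs, call the level $j$ \emph{exceptional}. Let $F$ be the set of triples with at most $J/\ell$ exceptional levels. Given $(\omega,y,S_J)$, the index $\theta$ is determined by successive choices of children. By Step 1, the number of $\theta\in S_J$ with $(\theta,\omega,y)\in F$ is at most
$$
2^J\,24^{kJ}(16c_0^{-\ell})^{kJ/\ell}\le C_2^J.
$$
H\"older's inequality for these sums gives
\begin{equation}\label{e.few}
\int\EE_\mm\big(|M_0|1_F\,\big|\,\mathcal F_J\big)^p\,d\mm\le C_2^{J\varepsilon}\sum_\theta\|g_\theta\|_p^p\le2.
\end{equation}

Let $\delta=J^{-1/8}$, and let $Z$ be the set where $|M_j|>\delta$ for all $j$. The set where $W_0<e^{-2C_1L}W_J$ has measure $\lesssim e^{-C_1L}$, by the bound on the size of a class. Outside it, $(W_j/W_J)^\varepsilon\ge e^{-2C_1T}$ for all $j$. Each triple in $Z\setminus F$ has more than $J/\ell$ exceptional levels. Hence \eqref{e.key} gives
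$$
\mm(Z\setminus F)\lesssim e^{-C_1L}+J^{-1}\delta^{-2}\sqrt J\lesssim J^{-1/4}.
$$
Run the martingale from $j=J$ downwards. Stop it the first time $|M_j|\le\delta$, or at $j=0$ if this never happens. The stopped value has modulus at most $\delta+O(1)1_{Z\setminus F}+|M_0|1_F$, and its conditional expectation given $\mathcal F_J$ is $M_J$. With \eqref{e.few}, this gives $\|M_J\|_{L^p(\mm)}\le2^{1/p}+o(1)$ as $J\to\infty$, which proves (ii).
\end{proof}

\subsection{A criterion for smoothing}

Let $h$ be the entropy of $\PP$. Suppose that we are given positive numbers $r_w$ with $r_{uw}\asymp r_ur_w$ and $r_w\lesssim\rho^{|w|}$, such that $-\frac1n\log r_{\omega|n}\to\chi$ almost surely. For $\pi:\Omega_i\to\R$ put $\pi^u(\omega)=\pi(u\omega)$. For words $u,v$ starting at $i$, with the same length and the same terminal vertex, put
$$
d(u,v)=\osc(\pi^u-\pi^v).
$$
Consider the following conditions, in which $a,a'$ are letters:
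\begin{itemize}
\item[(A1)] $\osc\pi^u\asymp r_u$;
\item[(A2)] $d(ua,va)\ge c_0d(u,v)$ and $d(uw,vw)\le C_0\rho^{|w|}d(u,v)$;
\item[(A3)] $d(ua,va')\gtrsim r_u$ if $a\ne a'$.
\end{itemize}

\begin{prop}\label{p.criterion}
Assume {\rm(A1)--(A3)}, and let $u_0$ be a word ending at $i$. Then for every $0<\beta<h/\chi$, the measure $\nu=\pi_*\PP_{u_0}$ satisfies \eqref{e.smoothing} for some $p>1$.
\end{prop}

\begin{proof}
We abbreviate $\PP_{u_0u}$ to $\PP_u$. After rescaling, we must estimate $\int\tau_{\xi\pi(\omega)}g\,d\PP_\emptyset$ for $g\in\mathcal B_p$. We choose large constants $T,K,L,D$, in this order, where $L$ comes from Lemma~\ref{l.dec} with $\zeta=K^{-2}$, and $\rho^L\le\zeta$. Until Step 4, implicit constants do not depend on these choices. For a $\mathcal B_p$-valued function put
$$
\|G\|=\sup_\omega\|G(\omega)\|_p+K\Lip G.
$$
By (A2) and (A3), if the longest common suffix of $u\ne v$ has length $m$, then
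\begin{equation}\label{e.suffix}
d(u,v)\gtrsim c_0^mr_u.
\end{equation}

\smallskip
\emph{Step 1: Generations.} For $n=0,L,2L,\dots$ we construct a set $\mathcal U_n$ of words of length $n$, and functions $G_u:\Omega_u\to\mathcal B_p$ for $u\in\mathcal U_n$. Distinct words of $\mathcal U_n$ with the same terminal vertex will satisfy $\xi d(u,v)\ge\zeta$. To each $u$ we associate
$$
I_u=\int\tau_{\xi\pi(u\omega)}G_u(\omega)\,d\PP_u(\omega).
$$
We start with $\mathcal U_0=\{\emptyset\}$ and $G_\emptyset\equiv g$.

Given $\mathcal U_n$, \emph{retire} the words with $\xi r_u\le D$. Group the others according to their terminal vertex. By (A2), the functions $\xi\pi^u$ of each group form a regular family, and we apply Lemma~\ref{l.dec} to it. For $|w|=L$ and a class $S\in\mathcal P_w$ with center $s$, put the word $sw$ in $\mathcal U_{n+L}$. Define $G_{sw}=\PP_s[w]\,G_S$, where
$$
G_S(\omega)=\sum_{u\in S}\frac{d\PP_u}{d\PP_s}(w\omega)\;\tau_{\xi\pi(uw\omega)-\xi\pi(sw\omega)}\,G_u(w\omega).
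$$
Then $\sum_{u\in\mathcal U_{n+L}}I_u$ equals the sum of $I_u$ over the words of $\mathcal U_n$ that were not retired.

The new words are separated as required. For $sw$ and $s'w$ this is part (i) of the lemma. For $sw$ and $s'w'$ with $w\ne w'$ it follows from \eqref{e.suffix}, because $\xi r_s>D$ and $D$ is large compared with $L$.

\smallskip
\emph{Step 2: The new functions.} For $u\in S$ we have $\xi d(u,s)\le c_0^{-L}$. If $D$ is large, (A1) gives $r_u\asymp r_s$. Also, by \eqref{e.suffix}, the words $u$ and $s$ have such a long common suffix that the left-hand side of \eqref{e.gibbs} for this pair is at most $\zeta$. The shifts in the definition of $G_S$ have $\Lip\le4C_0\zeta$. Together with Bernstein's inequality and $\rho^L\le\zeta$, this gives
$$
\Lip G_S\lesssim\zeta\sum_{u\in S}\|G_u\|.
$$
Let $g_u$ be a fixed value of $G_u$, so that $\|G_u(\omega)-g_u\|_p\le\|G_u\|/K$. For every $\omega\in\Omega_w$ we obtain
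\begin{align*}
\|G_S\|&\le\|G_S(\omega)\|_p+(K+1)\Lip G_S\\
&\le\Big\|\sum_{u\in S}\tau_{\xi\pi(uw\omega)}g_u\Big\|_p+\frac{O(1)}K\sum_{u\in S}\|G_u\|.
\end{align*}
Since $(\#S)^\varepsilon\le e^{C_1T}$, we can fix $K$, depending only on $T$, so that
\begin{equation}\label{e.packet}
\|G_S\|^p\le2\Big\|\sum_{u\in S}\tau_{\xi\pi(uw\omega)}g_u\Big\|_p^p+2\sum_{u\in S}\|G_u\|^p.
\end{equation}

\smallskip
\emph{Step 3: Contraction.} Put $\kappa_u=(\xi r_u)^{-\beta\varepsilon}$ and $\Phi_n=\sum_{u\in\mathcal U_n}\kappa_u\|G_u\|^p$. For large $L$, the weights $\kappa_u$ within one class differ by a factor of at most $2$. Apply Lemma~\ref{l.dec}(ii) with $g_u$ replaced by $0$ whenever $\kappa_u\le t/2$. This does not affect classes with $\kappa_s>t$. Integrate over $t>0$ and use \eqref{e.packet}. For $Z_w=\sum_{S\in\mathcal P_w}\kappa_s\|G_S\|^p$ we find
$$
\sum_{|w|=L}\PP[w]Z_w\lesssim\Phi_n.
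$$
H\"older's inequality in \eqref{e.packet} also gives $Z_w\lesssim e^{C_1T}\Phi_n$ for every $w$. By the definition of $G_{sw}$,
$$
\Phi_{n+L}\lesssim\sum_{|w|=L}\PP[w]\big(\PP[w]r_w^{-\beta}\big)^\varepsilon Z_w.
$$
The factor $(\PP[w]r_w^{-\beta})^\varepsilon$ is always at most $e^{O(T)}$. By the Shannon--McMillan theorem, it is at most $e^{-T(h-\beta\chi)/2}$ outside a set of words whose probability tends to $0$ as $L\to\infty$. Hence
$$
\Phi_{n+L}\lesssim\big(e^{-T(h-\beta\chi)/2}+o(1)\big)\Phi_n,
$$
where $o(1)\to0$ as $L\to\infty$ with $T$ fixed. Choosing $T$ and then $L$ large, we get $\Phi_{n+L}\le\Phi_n/2$.

\smallskip
\emph{Step 4: Summation.} Since $r_u\lesssim\rho^{|u|}$, the process ends after finitely many generations. The integral to be estimated is therefore the sum of $I_u$ over all retired words. For a retired word, $\xi\pi^u$ has oscillation $O(D)$. By separation and (R1), only boundedly many words retire in each generation. Each of them satisfies $\|I_u\|_p\le\|G_u\|\lesssim\Phi_n^{1/p}$. The total is $\lesssim\Phi_0^{1/p}\lesssim\xi^{-\beta\varepsilon/p}\|g\|_p$, and $\varepsilon/p=1-1/p$.
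\end{proof}

\subsection{Rough horseshoes satisfy the criterion}

We use the standard description of a horseshoe by a fine Markov partition; see \cite{PT,PY}. The vertices of our graph label disjoint rectangles $I_i\times J_i$ in smooth charts, and $\Lambda$ is the maximal invariant set of their union. Each edge $a$ from $i$ to $j$ labels a branch $f(x,y)=(x',y')$, given implicitly by smooth functions:
$$
x=A_a(x',y),\qquad y'=B_a(x',y),\qquad(x',y)\in I_j\times J_i.
$$
The derivatives $\partial_1A_a$ and $\partial_2B_a$ do not vanish. For some $b<1$ we have $|\partial_1A_a|+|\partial_2A_a|\le b$ and $|\partial_1B_a|+|\partial_2B_a|\le b$. Different branches have disjoint compact domains and disjoint images.

Each $\omega\in\Omega_i$ determines a local stable leaf $x=s_\omega(y)$ with $|s_\omega'|\le b$. These functions are uniformly bounded in $C^2$, and depend H\"older continuously on $\omega$ in the $C^1$ norm. Let $r_w$ be the width of the strip of points that follow $w$. Bounded distortion gives $r_{uw}\asymp r_ur_w$.

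A \emph{horizontal curve} is a smooth graph $y=Y(x)$ crossing a rectangle, with $|Y'|\le1$. Fix a horizontal curve $Y_\emptyset$ in the $i$-th rectangle and a smooth function $\varphi_\emptyset:I_i\to\R$ with nonvanishing derivative. Its forward images give horizontal curves $Y_u$ and functions $\varphi_u$ through
$$
T_{u,a}(x)=A_a\big(x,Y_u(T_{u,a}x)\big),\quad Y_{ua}(x)=B_a\big(x,Y_u(T_{u,a}x)\big),\quad\varphi_{ua}=\varphi_u\circ T_{u,a}.
$$
We have $1\lesssim|T_{u,a}'|\le b$ and $|\varphi_u'|\asymp r_u$. By the usual graph transform estimates, $Y_u$, $T_{u,a}$ and $\varphi_u'/r_u$ are bounded in every $C^k$, uniformly in $u$.

Let $X_u(\omega)$ be the $x$-coordinate of the intersection of $Y_u$ with $s_\omega$, and define
\begin{equation}\label{e.pi}
\pi=\varphi_\emptyset\circ X_\emptyset.
\end{equation}
Then $\pi^u=\varphi_u\circ X_u$, and (A1) holds.

Let $u\ne v$ have the same length and terminal vertex. Subtracting the defining equations gives
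\begin{equation}\label{e.diff}
Y_{ua}-Y_{va}=m\cdot(Y_u-Y_v)\circ T_{u,a},\qquad T_{u,a}-T_{v,a}=m'\cdot(Y_u-Y_v)\circ T_{u,a}.
\end{equation}
Here $m=\overline{\partial_2B_a}/(1-\overline{Y_v'}\;\overline{\partial_2A_a})$ and $m'=\overline{\partial_2A_a}/(1-\overline{Y_v'}\;\overline{\partial_2A_a})$, where a bar denotes the average over the segment between the two arguments. Both functions are uniformly bounded in every $C^k$, and $|m|\gtrsim1$.

If $u$ and $v$ end in different letters, then $|Y_u-Y_v|\gtrsim1$. Iterating \eqref{e.diff} from the last place where $u$ and $v$ differ shows that, in all cases, the derivatives of $\log|Y_u-Y_v|$ of each positive order are uniformly bounded. Put
$$
t(u,v)=\sup|Y_u-Y_v|,\qquad e(u,v)=r_v\,t(u,v).
$$
For some $c>0$ we then have
\begin{equation}\label{e.e}
e(ua,va)\ge c\,e(u,v),\qquad e(ua,va')\asymp r_v\quad\text{if }a\ne a'.
\end{equation}

Let $\widehat\varphi_u=(\varphi_u-\min\varphi_u)/r_u$. From now on $k$ denotes a fixed integer with $b^k\le c/2$ and $k\ge j+2$, where $j$ comes from the definition of roughness.

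\begin{lemma}\label{l.poly}
There are a polynomial $Q$ of degree less than $k$ and a function $E$ with $\|E\|_{C^k}\lesssim1$ such that
$$
\varphi_u-\varphi_v=Q\circ\widehat\varphi_u+e(u,v)E.
$$
\end{lemma}

\begin{proof}
Let $u_0,v_0$ be the prefixes of $u,v$ that end at the last differing letter. Let $u_l,v_l$, for $0\le l\le n$, be their successive extensions, with $u_n=u$ and $v_n=v$. Put $e_l=e(u_l,v_l)$, and let $\Psi_l=\varphi_{v_l}\circ\varphi_{u_l}^{-1}$. The domains of the $\Psi_l$ are nested intervals of length $\asymp r_{u_l}$.

Set $\Delta_0=\Psi_0$, and $\Delta_l=\Psi_l-\Psi_{l-1}$ on the domain of $\Psi_l$. If $a$ is the last letter of $u_l$ and $l\ge1$, then
$$
\Delta_l\circ\varphi_{u_l}=\varphi_{v_{l-1}}\circ T_{v_{l-1},a}-\varphi_{v_{l-1}}\circ T_{u_{l-1},a}.
$$
By \eqref{e.diff} and \eqref{e.e}, this has $C^k$ norm $\lesssim e_l$. Hence $|\Delta_l^{(k)}|\lesssim e_lr_{u_l}^{-k}$. The same bound holds for $l=0$, since $e_0\asymp r_{v_0}$.

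Replace each $\Delta_l$ by its Taylor polynomial of degree $k-1$ at a point of the domain of $\Psi_n$. The remainder, composed with $\varphi_u$, has $C^k$ norm
$$
\lesssim e_l(r_u/r_{u_l})^k\lesssim e_n(b^k/c)^{n-l}\le2^{l-n}e_n.
$$
Summing over $l$ shows that $\varphi_v=\Psi_n\circ\varphi_u$ is a polynomial in $\varphi_u$ of degree less than $k$, up to an error of $C^k$ norm $O(e_n)$.
\end{proof}

Write $\|Q\|$ for the largest modulus of a nonconstant coefficient of $Q$.

\begin{lemma}\label{l.main}
If $\Lambda$ is rough, then $d(u,v)\asymp\|Q\|+e(u,v)$, and $\pi$ satisfies {\rm(A2)} and {\rm(A3)}.
\end{lemma}

\begin{proof}
Abbreviate $e=e(u,v)$ and $t=t(u,v)$. Subtracting the equations $X_u=s_\omega(Y_u(X_u))$ and $X_v=s_\omega(Y_v(X_v))$ gives
\begin{equation}\label{e.rough}
\pi^u-\pi^v=(Q\circ\widehat\varphi_u+eE)(X_u)+eZ,\qquad Z=\frac{\overline{\varphi_v'}}{r_v}\cdot\frac{(Y_u-Y_v)(X_u)}{t}\cdot\frac{\overline{s_\omega'}}{1-\overline{s_\omega'}\;\overline{Y_v'}}.
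\end{equation}
The functions $X_u$ and $Z$ are uniformly bounded and uniformly H\"older in $\omega$. Thus, if $\rho$ is close enough to $1$,
\begin{equation}\label{e.upper}
d(uw,vw)\lesssim\rho^{|w|}(\|Q\|+e).
\end{equation}
Every cylinder $[a]$ contains $k$ points at which the values of $\widehat\varphi_u\circ X_u$ are uniformly separated. Lagrange interpolation at these points gives
\begin{equation}\label{e.interp}
\|Q\|\lesssim d(ua,va)+e\le d(u,v)+e.
\end{equation}

We claim that $d(u,v)\gtrsim e(u,v)$. Otherwise there is a sequence of pairs with $d/e\to0$. Appending a common word $w$ to a pair does not increase $d$, and by \eqref{e.e} it multiplies $e$ by at least $c^{|w|}$. We append words that end in longer and longer pieces of the past itinerary of the point $z$ in the definition of roughness. If their lengths grow slowly enough, we still have $d/e\to0$. In addition, $Y_u$ and $Y_v$ now converge, with all derivatives, to the graph $Y_*$ of the local unstable manifold of $z$.

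By \eqref{e.interp} and Lemma~\ref{l.poly}, the functions $(\varphi_u-\varphi_v)/e$ are bounded in $C^k$ modulo constants. Pass to a subsequence along which they converge in $C^{k-1}$ modulo constants. We may also assume that $\varphi_v'/r_v$ and $(Y_u-Y_v)/t$ converge to smooth nonvanishing functions. Divide \eqref{e.rough} by $e$ and take the limit. The left-hand side has oscillation tending to zero. Hence there is a function $F\in C^{k-1}$ such that
$$
\frac{s_\omega'(Y_*(x))}{1-s_\omega'(Y_*(x))\,Y_*'(x)}=F(x)
$$
whenever $(x,Y_*(x))$ lies on the leaf $s_\omega$. The nonvanishing $C^{k-1}$ vector field $(F,1+FY_*')$ along $Y_*$ then spans $E^s$ at all points of $\Lambda$ on this curve. This contradicts roughness and proves the claim.

The claim, \eqref{e.upper} and \eqref{e.interp} give $d(u,v)\asymp\|Q\|+e$, together with the second part of (A2). The claim and \eqref{e.e} give $d(ua,va)\gtrsim e$. By \eqref{e.interp}, also $d(ua,va)\gtrsim\|Q\|$, which proves the first part of (A2). Finally, (A3) follows from the claim, \eqref{e.e} and the symmetry of $d$.
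\end{proof}

\subsection{Proofs of Theorems \ref{t.sets} and \ref{t.measures}}

\begin{proof}[Proof of Theorem~\ref{t.measures}]
The future itinerary of a $\mu$-distributed point is distributed according to a Gibbs measure $\PP$ on $\Omega$ \cite{Bo}. Cut the domain of the holonomy into small two-sided cylinders and iterate forward. By the inclination lemma, the corresponding arcs of $\gamma$ give horizontal curves, on which the parameter of $\gamma$ defines the functions $\varphi_\emptyset$. Thus $\nu$ is a finite sum of multiples of measures $\pi_*\PP_{u_0}$, with $\pi$ as in \eqref{e.pi}. Part (a) follows from Lemma~\ref{l.main} and Proposition~\ref{p.criterion}. Finitely many pieces admit a common $p$, because interpolation with the trivial $L^1$ bound allows us to decrease $p$.

For (b), let $s<\dH\eta$, or $s=0$ if $\dH\eta=0$. Then $\eta$ is a countable sum of compactly supported measures satisfying $\eta(B_r(x))\lesssim r^s$, and it suffices to treat one of them. Use a smooth partition of unity in frequency to split $\eta$ into a smooth part and pieces $\eta_\xi$ with spectrum in $\pm[\xi,2\xi]$, where $\xi=(3/2)^n$. We have $\|\eta_\xi\|_1\lesssim1$ and $\|\eta_\xi\|_\infty\lesssim\xi^{1-s}$. By interpolation and (a),
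$$
\|\nu*\eta_\xi\|_p\lesssim\xi^{(1-s-\beta)(1-1/p)}.
$$
If $s+\beta>1$, these bounds are summable, so $\nu*\eta$ has a density in $L^p$.

If $s+\beta<1$, convolve $\nu*\eta$ with a nonnegative band-limited approximate identity at scale $\delta$. Only the frequencies $\xi\lesssim1/\delta$ contribute, and we obtain
$$
\sum_I(\nu*\eta)(I)^p\lesssim\delta^{(s+\beta)(p-1)},
$$
where $I$ runs over the dyadic intervals of length $\delta$. Chebyshev's inequality and the Borel--Cantelli lemma give $\dH(\nu*\eta)\ge s+\beta$. Now let $s\to\dH\eta$ and $\beta\to\dH\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.sets}]
The set $C$ is a countable union of sets $\pi(\Omega_i)$ as in \eqref{e.pi}. Each has Hausdorff and box dimension equal to the unstable dimension $d^u$ of $\Lambda$ \cite{MM,PT}. This gives $\dH(C+K)\le d^u+\dH K$.

The equilibrium state of $-d^u\log|Df|_{E^u}|$ has a transverse measure $\nu$ on $C$ with $\dH\nu=d^u$ \cite{MM}. By Frostman's lemma \cite[Theorem~8.8]{Mat}, compact subsets of $K$ carry measures $\eta$ with $\dH\eta$ arbitrarily close to $\dH K$. Since $\nu*\eta$ is carried by $C+K$, Theorem~\ref{t.measures}(b) completes the proof.
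\end{proof}

\subsection{Criteria for roughness}

Part (a) of the next lemma is the classical Anosov obstruction to smoothness; compare \cite{HK}.

\begin{lemma}\label{l.rough}
Suppose that in smooth coordinates near a periodic point of $\Lambda$, an iterate of $f$ has one of the following forms. Then $\Lambda$ is rough.
\begin{itemize}
\item[(a)] $(x,y)\mapsto(xM(xy),\,y/M(xy))$, with $M(0)>1$ and $M'(0)\ne0$.
\item[(b)] $(x,y)\mapsto(\lambda_ux,\lambda_sy)$, where $0<\lambda_s<1<\lambda_u$, the number $\kappa=-\log\lambda_s/\log\lambda_u$ is not an integer, and $E^s$ is not vertical at some point of $\Lambda$ on the $x$-axis.
\end{itemize}
\end{lemma}

\begin{proof}
At points $(x,0)\in\Lambda$, let $E^s$ be spanned by $(\sigma(x),1)$. Take such a point with $x\ne0$, and let $x_n\to0$ be its backward orbit.

In case (a), invariance of $E^s$ reads $\sigma(M(0)x)=M(0)^2\sigma(x)+M(0)M'(0)x^2$. So $\sigma(x_n)/x_n^2$ is an arithmetic progression with nonzero step. Thus $\sigma(x_n)/x_n\to0$ while $|\sigma(x_n)|/x_n^2\to\infty$, which is impossible for a $C^2$ function.

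In case (b), start at a point with $\sigma(x)\ne0$. Then $|\sigma(x_n)|$ is a nonzero constant multiple of $|x_n|^{1+\kappa}$. This is impossible for a $C^j$ function with $j>1+\kappa$.
\end{proof}

By Sternberg's linearization theorem, case (b) can be arranged by an arbitrarily small perturbation. One first makes $\kappa$ irrational, and then tilts the stable direction at a homoclinic point.

\begin{remark}
Roughness does not require any variation of the multipliers. Consider a horseshoe with full affine branches
$$
(x,y)\mapsto(Nx+c_ay+u_a,\;y/N+v_a),
$$
where the shears $c_a$ are not all equal. The stable slope is $-\sum_{n\ge0}c_{\omega_n}N^{-1-2n}$. It oscillates by $\asymp N^{-2n}$ on cylinders of width $\asymp N^{-n}$. A $C^2$ extension would have vanishing first and second derivatives on the Cantor set, and so would oscillate by $o(N^{-2n})$. Hence this horseshoe is rough, although its unstable derivative is constant.
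\end{remark}

\section{The Square Fibonacci Hamiltonian}

\subsection{The trace map}

The map $T(x,y,z)=(2xy-z,x,y)$ preserves the smooth surface
$$
S_\lambda=\{x^2+y^2+z^2-2xyz=1+\lambda^2/4\},
$$
and $T^2$ preserves an analytic area form on it. We use the following known facts, valid for every $\lambda>0$.
\begin{itemize}
\item The points of $S_\lambda$ with bounded full orbit form a horseshoe $\Lambda_\lambda$ \cite{Cas,DG09,Can}.
\item The line $\gamma(E)=(\frac{E-\lambda}2,\frac E2,1)$ is transversal to $W^s(\Lambda_\lambda)$, and $\Sigma_\lambda=\gamma^{-1}(W^s(\Lambda_\lambda))$ \cite{Su,DGY}.
\item The density of states $\nu_\lambda$ is a finite sum of multiples of transverse measures of the measure of maximal entropy on $\Lambda_\lambda$ \cite{DG12,DGY}.
\end{itemize}

\subsection{Proof of Theorem~\ref{t.fib} and Corollary~\ref{c.square}}

It remains to show that $\Lambda_\lambda$ is rough. By Moser's theorem \cite{Mo}, an analytic area-preserving map has the form $(\xi,\eta)\mapsto(\xi M(\xi\eta),\eta/M(\xi\eta))$ in analytic coordinates near a hyperbolic fixed point. Leclerc \cite{Le} computed the obstruction to smoothness at a point of period two, asymptotically as $\lambda\to0$. We compute it exactly.

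\begin{lemma}\label{l.twist}
For every $\lambda>0$, the map $T^2$ has a fixed point in $\Lambda_\lambda$ at which $M(0)>1$ and $M'(0)\ne0$.
\end{lemma}

\begin{proof}
Orbits on $S_\lambda$ have the form $\frac12(X_{n+1},X_n,X_{n-1})$, where
\begin{equation}\label{e.rec}
X_{n+1}+X_{n-2}=X_nX_{n-1},\qquad X_n^2+X_{n-1}^2-X_{n+1}X_{n-2}=\lambda^2+4.
\end{equation}
Subtracting two consecutive instances of the first equation gives
\begin{equation}\label{e.rec2}
X_{n+2}-X_{n-2}=(1+X_n)(X_{n+1}-X_{n-1}).
\end{equation}
Let $S>4$ solve $(S-4)(S+1)=\lambda^2$, and let $P,Q>1$ satisfy $P+Q=PQ=S$. The sequence equal to $P$ for even $n$ and to $Q$ for odd $n$ solves \eqref{e.rec}. At the corresponding fixed point of $T^2$, the differential in $\R^3$ has trace $2S$ and determinant $1$. One eigenvalue is $1$, because $T$ has a first integral. So $M(0)+M(0)^{-1}=2S-1$, and we may take $M(0)>1$. Put $N=2S+1=(1+P)(1+Q)$.

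Use Moser's coordinates, and set $I=\xi\eta$, $m=\sqrt{M(I)}$ and $c=m+m^{-1}$, so that $c(0)^2=N$. There are analytic functions $E$ and $O$ such that $X_n=E(m^n\xi,m^{-n}\eta)$ for even $n$ and $X_n=O(m^n\xi,m^{-n}\eta)$ for odd $n$. Write
$$
E=E_0(I)+\sum_{l\ge1}\big(E_l(I)\xi^l+E_{-l}(I)\eta^l\big),
$$
and likewise for $O$. Every identity below has a companion, obtained by changing the parity of $n$, in which $E,P$ are exchanged with $O,Q$.

At $I=0$, the linear terms of \eqref{e.rec2} give $cE_{\pm1}=(1+P)O_{\pm1}$. These coefficients are nonzero, since $(\xi,\eta)$ are coordinates. After rescaling $\eta$, we may therefore assume that $E_{-1}=E_1$ and $O_{-1}=O_1$ at $I=0$. Put
$$
J=cE_1O_1=(1+P)O_1^2=(1+Q)E_1^2>0,
$$
all evaluated at $I=0$.

Modulo $I^2$, the coefficient of $\xi$ in \eqref{e.rec2} gives
$$
cE_1(1-IO_2)=O_1(1+E_0-IE_2).
$$
Multiply this by its companion and differentiate at $I=0$. With a dot denoting this derivative,
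\begin{equation}\label{e.cdot}
(c^2)^{\textstyle\cdot}=(1+Q)(\dot E_0+PE_2)+(1+P)(\dot O_0+QO_2).
\end{equation}

At $I=0$, the coefficient of $\xi^2$ in \eqref{e.rec2} gives $(N-2)E_2-(1+P)O_2=J/N$. Solving this together with its companion, we find
$$
E_2=\frac{J(2S+P)}{2SN(2S-3)},\qquad O_2=\frac{J(2S+Q)}{2SN(2S-3)}.
$$
Hence
\begin{equation}\label{e.part1}
(1+Q)PE_2+(1+P)QO_2=\frac{J(4S-1)}{N(2S-3)}.
\end{equation}

The coefficients of $I$ in the two equations \eqref{e.rec} give
\begin{align*}
(1-Q)\dot E_0+(1-P)\dot O_0&=J,\\
(2P-Q)\dot E_0+(2Q-P)\dot O_0&=(N-3)J-2E_1^2-2O_1^2=\frac{J(4S^2-4S-6)}N.
\end{align*}
Multiply the first by $-(2S+3)$ and the second by $2$, add them, and divide by $2S-3$:
\begin{equation}\label{e.part2}
(1+Q)\dot E_0+(1+P)\dot O_0=\frac{J(4S^2-16S-15)}{N(2S-3)}.
\end{equation}
Substituting \eqref{e.part1} and \eqref{e.part2} into \eqref{e.cdot} yields
$$
(c^2)^{\textstyle\cdot}=\frac{4J(S-4)(S+1)}{N(2S-3)}=\frac{4\lambda^2J}{(2S+1)(2S-3)}\ne0.
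$$
Since $c^2=M+M^{-1}+2$, it follows that $M'(0)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.fib} and Corollary~\ref{c.square}]
By Lemmas~\ref{l.twist} and~\ref{l.rough}(a), the horseshoe $\Lambda_\lambda$ is rough for every $\lambda>0$. Theorem~\ref{t.fib} follows from Theorems~\ref{t.sets} and~\ref{t.measures} and the three facts listed above. For the corollary, take $K=\Sigma_{\lambda_2}$ and $\eta=\nu_{\lambda_2}$, and recall from \cite{DG} that $\nu_{\lambda_1}*\nu_{\lambda_2}$ is singular when $D_\nu<1$.
\end{proof}

\end{document}
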